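\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Ms}{\mathbf{M}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\hocolim}{hocolim}

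\title[Spaces of Singular Submanifolds]{Spaces of Singular Submanifolds\\ and Smooth Approximation of Sweepouts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Randal-Williams has identified the homotopy type of the cobordism category of submanifolds of a manifold $M$, and asked for a corresponding space of singular submanifolds. We show that the submanifolds of $M$ with singular set of a given dimension form a space equivalent to that of maps from $M$ to a Postnikov section of a Thom space.

We also prove a version with control on volume. Any family of integral cycles with continuous mass, in any codimension and with any number of parameters, can be approximated, with almost the same volumes, by a continuous family of embedded submanifolds which are smooth outside a set that is finite or of codimension five. This extends the theorem of Almgren, Browder, Caldini and De Lellis from single cycles to families, and shows that Almgren--Pitts widths can be computed with embedded sweepouts.
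\end{abstract}
\maketitle

\section{Introduction}

There are two well-known ways to assemble the submanifolds of a manifold $M$ into a space in which their topology may change. One is the classifying space of the category of cobordisms embedded in $[0,1]\times M$. Randal-Williams \cite{RW}, following Galatius, Madsen, Tillmann and Weiss \cite{GMTW}, identified it with a space of sections of a bundle of Thom spaces. Its points are not subsets of $M$, and he asked \cite[\S 9]{RW} for a space of \emph{singular submanifolds} to play the same role. The other is the space of flat cycles, which Almgren \cite{Almgren} identified with a space of maps to an Eilenberg--MacLane space. Min-max theory is the study of the volume functional on this space, but its points can be very far from submanifolds. This paper is about the spaces which lie between the two.

Throughout, $M$ is a closed connected Riemannian $n$-manifold, and
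$$2\le k<n,\qquad c=n-k,\qquad 0\le s\le k-2.$$
We treat two cases together. In the \emph{oriented case} $M$ and its submanifolds are oriented, $G=\bZ$, and $T$ is the Thom space $MSO(c)$. In the \emph{unoriented case} $G=\bZ/2$ and $T=MO(c)$. We write $P_jT$ for the Postnikov section of $T$ having no homotopy above degree $j$.

Let $\cS^s_k(M)$ be the space of pairs $(X,\Sigma)$, where $\Sigma\subset M$ is a non-empty compact set with Hausdorff measure $\cH^{s+1}(\Sigma)=0$, and $X$ is a smooth $k$-dimensional submanifold of $M\setminus\Sigma$ which is closed as a subset. Convergence is smooth convergence away from the singular set of the limit (see \S\ref{sec:space}). When $s=0$ one may require $\Sigma$ to be finite without changing the weak homotopy type.

\begin{MainThm}\label{thm:A}
There is a weak homotopy equivalence
$$\cS^s_k(M)\simeq \map(M,P_{n-s-2}T).$$
\end{MainThm}

Our main theorem shows that volume puts no further obstacle in the way of making a family smooth. Let $\cZ_k(M;G)$ be the space of flat $k$-cycles of finite mass, with flat norm $\Fl$ and mass $\Ms$. A \emph{sweepout} is a map $\Phi:P\to\cZ_k(M;G)$ from a compact polyhedron which is continuous in the flat norm and for which $\Ms\circ\Phi$ is continuous. These are the $\mathbf F$-continuous families of min-max theory \cite{Pitts,MN}. A sweepout has an \emph{Almgren class} $[\Phi]\in H^c(P\times M;G)$, recalled in \S\ref{sec:cycles}. We call a continuous map $p\mapsto(X_p,\Sigma_p)$ from $P$ to $\cS^s_k(M)$ an \emph{embedded sweepout} if each $X_p$ has finite volume and the multiplicity one cycles $[X_p]$ form a sweepout.

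\begin{MainThm}\label{thm:B}
Let $\Phi:P\to\cZ_k(M;G)$ be a sweepout, and suppose that $[\Phi]$ is the pullback of the Thom class along some map $P\times M\to P_{n-s-2}T$. Then for every $\epsilon>0$ there is an embedded sweepout $P\to\cS^s_k(M)$ such that
$$\Fl\big([X_p]-\Phi(p)\big)<\epsilon\quad\text{and}\quad \vol(X_p)<\Ms(\Phi(p))+\epsilon\qquad\text{for all }p\in P.$$
Each $\Sigma_p$ is a finite union of smooth images of simplices of dimension at most $s$. In particular it is finite if $s=0$.
\end{MainThm}

The first few Postnikov sections of $T$ are Eilenberg--MacLane spaces, and for these the hypothesis is empty.

\begin{MainCor}\label{cor:C}
Take $s=\max(k-5,0)$ in the oriented case and $s=\max(k-3,0)$ in the unoriented case. If $c=1$, or if $c=2$ in the oriented case, one may take $s=0$ for every $k$. Then
\begin{enumerate}[(i)]
\item $\cS^s_k(M)$ has the weak homotopy type of $\cZ_k(M;G)$;
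\item the conclusion of Theorem \ref{thm:B} holds for every sweepout;
\item for every $\zeta\in H^c(P\times M;G)$ the width $\inf_{[\Phi]=\zeta}\max_p\Ms(\Phi(p))$ is unchanged if the infimum is taken over embedded sweepouts in $\cS^s_k(M)$ only.
\end{enumerate}
\end{MainCor}

Thus for integral cycles of dimension $2\le k\le5$ in any codimension, and for hypersurfaces of any dimension at least two, min-max values are computed by families of embedded submanifolds having finitely many singular points and varying continuously in the smooth topology elsewhere. Families of this kind are the starting point of the smooth approach to min-max theory for hypersurfaces, as in \cite{DT}.

\vspace{2ex}

Let us compare these statements with earlier work. When $P$ is a point, Corollary \ref{cor:C} (ii) is essentially the approximation theorem of Almgren, Browder, Caldini and De Lellis \cite{ABCD}, which rests on Thom's calculations \cite{Thom}. They also show that codimension five cannot be improved. Versions for a single cycle with finite coefficients are given in \cite{Caldini,CS}. For families, Guth and Liokumovich \cite{GL}, building on \cite{Almgren,Pitts}, approximate by families of \emph{cycles} which vary only inside a few small balls at a time. We use this idea in an essential way, though we need a different construction in order to carry along a map to the Thom space. In codimension one, Dey \cite{Dey} approximates by discrete families of almost smooth hypersurfaces. Particular sweepouts by parametrised surfaces in high codimension are constructed in \cite{HC}.

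The homotopy theory behind the case $s=0$ of Theorem \ref{thm:A} is a topological counterpart of Gaitsgory's theorem on rational maps \cite{Gaitsgory}, and is closely related to non-abelian Poincar\'e duality \cite[\S 5.5.6]{Lurie}. That maps with singularities see only a truncation of their target is also familiar for Sobolev maps \cite{HL}.

In \S\ref{sec:slices} we return to the question of \cite{RW}. Slicing turns a generic embedded cobordism into a path in $\cS^0_k(M)$, but Theorem \ref{thm:A} describes a different homotopy type from that of the cobordism category. We show that this is not a defect of our topology: for cobordisms of dimension $d\not\equiv3\bmod 4$, \emph{no} topology on the set of singular slices makes slicing an equivalence.

\subsection{Outline}
In \S\ref{sec:space} we define $\cS^s_k(M)$, and in \S\ref{sec:poset} we express it as a homotopy colimit of spaces of submanifolds of open subsets of $M$. In \S\ref{sec:h} we apply the $h$-principle of \cite{RW} to prove Theorem \ref{thm:A}. After some recollections in \S\ref{sec:cycles}, Theorem \ref{thm:B} is proved in three steps. In \S\ref{sec:cut} we replace a sweepout by a discrete family, indexed by the vertices of a cubical complex, in which neighbours differ in one small ball. In \S\ref{sec:smooth} we smooth its members by a local rule, and in \S\ref{sec:fill} we fill in the cubes. The applications are in \S\ref{sec:widths} and \S\ref{sec:slices}.

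\section{The space \texorpdfstring{$\cS^s_k(M)$}{of singular submanifolds}}\label{sec:space}

By a \emph{continuous sheaf} we mean a sheaf of spaces $F$ on the open subsets of $M$ which is functorial for open embeddings, in such a way that the maps $\Emb(V,V')\times F(V')\to F(V)$ are continuous. We need three examples.
\begin{enumerate}[(i)]
\item The space $\Psi(V)$ of $k$-dimensional submanifolds of $V$ which are closed as subsets, oriented in the oriented case, with the topology of \cite{GRW} and \cite[\S 3]{RW}.
\item The space $\Gamma(V)$ of sections over $V$ of the bundle $E\to M$ whose fibre at $x$ is the one-point compactification of the space of (oriented) affine $k$-planes in $T_xM$.
\item The space $\map(V,Y)$, for a fixed space $Y$.
\end{enumerate}

\begin{defn}
Call $\Sigma\subset M$ \emph{thin} if it is compact, non-empty, and $\cH^{s+1}(\Sigma)=0$. For a continuous sheaf $F$, let $F^s(M)$ be the set of pairs $(x,\Sigma)$ with $\Sigma$ thin and $x\in F(M\setminus\Sigma)$. Give it the topology generated by the sets
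$$\{(x,\Sigma)\mid \Sigma\cap\overline V=\emptyset,\ x|_V\in O\},\qquad V\subset M\text{ open},\ O\subset F(V)\text{ open}.$$
We define $\cS^s_k(M):=\Psi^s(M)$, and write $\map^s(M,Y)$ in the third example.
\end{defn}

A continuous map from a compact polyhedron $D$ to $\Gamma^s(M)$ is thus a closed set $\Sigma\subset D\times M$ with thin fibres, together with a continuous section on its complement. For any $F$, enlarging such a set $\Sigma$ to another one $\Sigma'$ changes a map $D\to F^s(M)$ by a homotopy: use $\Sigma$ at times $t<1$ and $\Sigma'$ at time $1$.

\begin{lem}\label{lem:gp}
Let $\Sigma$ be thin, and let $L\subset M$ be a countable union of smooth images of discs of dimension at most $n-s-1$. There are arbitrarily small isotopies of $M$, supported near $\Sigma$, which move $\Sigma$ off $L$. In particular $M\setminus\Sigma\to M$ is $(n-s-1)$-connected.
\end{lem}
\begin{proof}
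Take a smooth family of diffeomorphisms $\varphi_a$ supported near $\Sigma$, for $a$ near $0$ in $\bR^l$, such that $\varphi_0=\mathrm{Id}$ and $a\mapsto\varphi_a(x)$ is a submersion for each $x\in\Sigma$. By the implicit function theorem, the set of $a$ for which $\varphi_a(\Sigma)$ meets $L$ is covered by countably many Lipschitz images of subsets of $\Sigma\times D^{l-s-1}$. As $\cH^l(\Sigma\times D^{l-s-1})=0$, this set has measure zero.
\end{proof}

\section{Poset models}\label{sec:poset}

\begin{defn}
A \emph{tube} is a compact codimension zero submanifold $H\subset M$ for which there exist a thin set $K\subset\Int H$, called a \emph{core}, and a diffeomorphism $H\setminus K\cong\partial H\times[0,\infty)$. Let $\cT$ be the poset of tubes under inclusion.
\end{defn}

\begin{lem}\label{lem:tubes}
If $\Sigma$ is thin and $U\supset\Sigma$ is open, there is a tube $H\subset U$ with $\Sigma\subset\Int H$.
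\end{lem}
\begin{proof}
Choose a compact codimension zero submanifold $W\subset U$ with $\Sigma\subset\Int W$. Choose a self-indexing Morse function $f$ on $W$, constant and maximal on $\partial W$, and a gradient-like vector field. Then $W'=\{f\le s+\frac12\}$ is a tube, with core the union of the descending manifolds of the critical points of index at most $s$.

The ascending manifolds of the other critical points have dimension at most $n-s-1$, so by Lemma \ref{lem:gp} we may arrange that they miss $\Sigma$. By compactness the downward flow then carries $\Sigma$ into $\Int W'$ in some finite time. Cut off the vector field near $\partial W$, and let $H$ be the preimage of $W'$ under the flow at this time.
\end{proof}

\begin{prop}\label{prop:poset}
There is a zig-zag of weak homotopy equivalences
$$F^s(M)\simeq\hocolim_{H\in\cT}F(M\setminus H),$$
natural for maps of continuous sheaves which commute with restriction to open subsets. Furthermore $B\cT$ is contractible.
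\end{prop}
\begin{proof}
Let $F_H\subset F^s(M)$ be the open subset where $\Sigma\subset\Int H$. By Lemma \ref{lem:tubes}, the tubes $H$ for which $F_H$ contains a given point form a non-empty cofiltered poset. Hence $\hocolim_H F_H\to F^s(M)$ is a weak equivalence, by \cite[Theorem A.3.1]{Lurie}. We claim that each restriction map $F_H\to F(M\setminus H)$ is a homotopy equivalence.

Choose a core $K$, and use an outer collar to extend $H\setminus K\cong\partial H\times[0,\infty)$ to an open subset $\partial H\times(-1,\infty)$ of $M$. Choose a diffeomorphism $\lambda_1:(-1,\infty)\to(-1,0)$, and a path $\lambda_t$, $t\in[0,1)$, of compactly supported diffeomorphisms of $(-1,\infty)$ starting at the identity. We may suppose that $\lambda_t(u)\le u$ for all $t$, with equality for $u\le-\frac12$, and that on each bounded interval $\lambda_t=\lambda_1$ for $t$ near $1$. These define diffeomorphisms $h_t$ of $M$ for $t<1$, and a diffeomorphism $h_1:M\setminus K\to M\setminus H$.

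We show that $x\mapsto(h_1^*x,K)$ is a homotopy inverse to restriction. On $F(M\setminus H)$ the composition is homotopic to the identity by pulling back along $h_t|_{M\setminus H}$. On $F_H$ use the homotopy given by $(h_t^*x,h_t^{-1}\Sigma)$ for $t<1$ and by $(h_1^*x,K)$ for $t=1$. It is continuous at $t=1$ because $h_t$ eventually agrees with $h_1$ on each compact subset of $M\setminus K$.

Finally, taking $F$ to be the one-point sheaf identifies $B\cT$ with the space of thin sets. This is contractible, by the homotopies which come from the inclusions $\Sigma\subset\Sigma\cup\{x_0\}\supset\{x_0\}$.
\end{proof}

\begin{rem}
When $s=0$ the tubes produced by Lemma \ref{lem:tubes} have finite cores. Using only these tubes, the same proof applies both to $F^0(M)$ and to its subspace on which $\Sigma$ is finite. The two are therefore weakly equivalent.
\end{rem}

\section{Applying Gromov's \texorpdfstring{$h$}{h}-principle}\label{sec:h}

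For a tube $H$ the manifold $M\setminus H$ has no compact component, so scanning gives a weak equivalence $\Psi(M\setminus H)\simeq\Gamma(M\setminus H)$ by \cite[Corollary 6.1 and \S 3.2]{RW}. Scanning is the linear approximation of manifold calculus \cite{Weiss}, so is represented by a zig-zag which is natural for inclusions of open sets. Proposition \ref{prop:poset} therefore gives
\begin{equation}\label{eq:scan}
\cS^s_k(M)\simeq\Gamma^s(M).
\end{equation}

A fibre of $E$ is the Thom space of the tautological bundle over the Grassmannian of (oriented) $c$-planes in $\bR^n$. This is a subcomplex of $T$ containing its $n$-skeleton. An embedding of $M$ in Euclidean space thus determines a map $E\to T$ which is $n$-connected on each fibre. Put $Y=P_{n-s-2}T$. The composition $E\to Y$ is then $(n-s-1)$-connected on each fibre.

\begin{prop}\label{prop:trunc}
The induced map $\Gamma^s(M)\to\map^s(M,Y)$ is a weak homotopy equivalence.
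\end{prop}
\begin{proof}
Let $D=[0,1]^m$, and suppose given a map $D\to\map^s(M,Y)$ with a lift on $\partial D$. This consists of a closed set $\Sigma\subset D\times M$ with complement $O$, a map $O\to Y$, and a lift to a section of $E$ on $\partial O=O\cap(\partial D\times M)$.

Use a smooth triangulation of $M$ to make $D\times M$ a polyhedron, and choose a locally finite linear triangulation of $(O,\partial O)$. Let $O'$ be the union of $\partial O$ and the $(n-s-1)$-skeleton. Let $J$ be the subcomplex of the barycentric subdivision spanned by the barycentres of simplices not in $O'$. Then $\dim J\le m+s$, and $O\setminus J$ deformation retracts to $O'$.

Choose $\varphi:O\to\bR^m$ which is linear on the barycentric subdivision and zero on the vertices outside $J$. Take its remaining values so small that its extension by zero to $\bR^m\times M$ is continuous, and $\frac12$-Lipschitz in the first variable. Take them also to be generic, so that $(p,x)\mapsto p+\varphi(p,x)$ has maximal rank on each simplex of $J$. Then $h(p,x)=(p+\varphi(p,x),x)$ is a homeomorphism of $D\times M$ fixing $\Sigma$ and $\partial D\times M$. Every fibre of $h(J)\to D$ is a countable union of convex cells of dimension at most $s$.

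We may therefore enlarge $\Sigma$ to $\Sigma\cup h(J)$, by a homotopy relative to $\partial D$. The new complement $O\setminus h(J)$ deformation retracts to $h(O')$, which is obtained from $\partial O$ by attaching cells of dimension at most $n-s-1$. By the connectivity of $E\to Y$ on fibres, the map $O\setminus h(J)\to Y$ is homotopic relative to $\partial O$ to one which lifts to a section of $E$ extending the given one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \eqref{eq:scan} and Propositions \ref{prop:trunc} and \ref{prop:poset},
$$\cS^s_k(M)\simeq\hocolim_{H\in\cT}\map(M\setminus H,Y).$$
Lemma \ref{lem:gp}, applied to a core, shows that $M\setminus H\to M$ is $(n-s-1)$-connected. As $Y$ has no homotopy above degree $n-s-2$, restriction $\map(M,Y)\to\map(M\setminus H,Y)$ is a weak equivalence. The result follows, since $B\cT$ is contractible.
\end{proof}

\section{Recollections on cycles}\label{sec:cycles}

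We refer to \cite{Federer} for flat chains, and to \cite[4.2.26]{Federer} and \cite{White} for coefficients in $\bZ/2$. Write $\|z\|$ for the mass measure of a chain $z$. A flat $(k-1)$-chain supported on an $\cH^{k-1}$-null set vanishes (\cite[4.1.20]{Federer}, \cite{White}). As $s\le k-2$, it follows that $[X]$ is a cycle whenever $(X,\Sigma)\in\cS^s_k(M)$ and $X$ has finite volume.

Write $A^\eta$ for the $\eta$-neighbourhood of $A\subset M$. Say that measures $\mu$ and $\nu$ are \emph{$\eta$-close} if $\mu(A)\le\nu(A^\eta)+\eta$ and $\nu(A)\le\mu(A^\eta)+\eta$ for all Borel sets $A$. This defines the Prokhorov metric, which metrises weak convergence. By lower semicontinuity of mass, flat convergence together with convergence of masses implies weak convergence of mass measures. Hence for a sweepout $\Phi$ the measures $\|\Phi(p)\|$ vary continuously. They have no atoms, so by compactness
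\begin{equation}\label{eq:omega}
\omega(r):=\sup_{p\in P,\ x\in M}\|\Phi(p)\|(B(x,r))\lra0\qquad\text{as }r\to0.
\end{equation}

Fix a smooth triangulation of $M$, and call a chain \emph{polyhedral} if it is simplicial in some linear subdivision. We use two standard facts.
\begin{enumerate}[(a)]
\item A polyhedral cycle of sufficiently small flat norm bounds a polyhedral chain whose mass is at most a constant times that norm. The constant depends only on $M$ and the fixed triangulation.
\item Every cycle is a flat limit of polyhedral cycles whose masses converge to its mass.
\end{enumerate}
The first follows from the isoperimetric inequality and the deformation theorem \cite[4.2.9]{Federer}, applied in fine edgewise subdivisions. For the second, approximate the cycle in flat norm by a polyhedral chain of almost the same mass, which can be done simplex by simplex, and use (a) to fill the boundary of this chain.

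Let $\Phi$ be a sweepout and $\eta>0$. Triangulate $P$ finely, and order its vertices. By (b) on vertices and then (a) on successive skeleta, there are polyhedral $(k+j)$-chains $F(\sigma)$, one for each $j$-simplex $\sigma$ of $P$, with the following properties.
\begin{enumerate}[(F1)]
\item $\partial F(\sigma)=F(\partial\sigma)$, and $\Ms(F(\sigma))\le\eta$ if $\dim\sigma\ge1$.
\item If the vertices $u,v$ and the point $p$ lie in a common simplex, then $\Fl(F(v)-\Phi(p))\le\eta$, and the measures $\|F(u)\|$, $\|F(v)\|$, $\|\Phi(p)\|$ are pairwise $\eta$-close.
\end{enumerate}
Thus $F$ is a chain map of degree $k$ from $C_*(P)$ to the chains of $M$. Poincar\'e duality in $M$ turns its chain homotopy class into the \emph{Almgren class} $[\Phi]\in H^c(P\times M;G)$. By (a), this is independent of all choices once $\eta$ is small, and is unchanged when $\Phi$ is perturbed slightly in the flat norm \cite{Almgren}.

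\section{Cutting up a sweepout}\label{sec:cut}

From now until the end of \S\ref{sec:fill}, let $\Phi$ be as in Theorem \ref{thm:B} and let $m=\dim P$. The letter $C$ denotes constants which depend only on $M$, $P$ and $\max\Ms\circ\Phi$. Constants $C_r$ may also depend on a scale $r$.

We take $Y=P_{n-s-2}T$ to be a minimal Kan complex, and do not distinguish it from its realisation. It has a single simplex in each dimension less than $c$, and $\pi_c(Y)=G$ because $n-s-2\ge c$. The Thom class is represented by a Kan fibration $Y\to K(G,c)$ to the standard Eilenberg--MacLane complex, maps into which are normalised cocycles.

For a triangulation $K$ of $M$, write $K'$ for its barycentric subdivision, with vertices ordered by inclusion of simplices. Write $\tau^*\subset K'$ for the closed cell dual to a simplex $\tau$, and $z[\tau]$ for the coefficient of $\tau$ in a chain $z$.

\begin{prop}\label{prop:cut}
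For every small $r>0$ there exist a finite cubical complex $Q$ of dimension at most $m$, a map $\pi:P\to Q$, and a smooth triangulation $K$ of $M$ of mesh less than $r/10$, together with a map $g_y:M\to Y$ and a simplicial $k$-cycle $z_y$ for each vertex $y$ of $Q$, such that:
\begin{enumerate}[(i)]
\item $g_y$ sends the dual cells of dimension less than $c$ to the basepoint, and on the dual of a $k$-simplex $\tau$ it represents $z_y[\tau]\in\pi_c(Y)$;
\item if $y,y'$ span an edge, there is a ball of radius $4r$ such that $g_y=g_{y'}$ on every dual cell disjoint from it;
\item $\|z_y\|(B(x,\rho))\le(m+1)\omega(\rho+r)+r$ for all $x$ and $\rho$;
\item if $y$ is a vertex of the smallest cube containing $\pi(p)$, then
$$\Ms(z_y)\le\Ms(\Phi(p))+r\quad\text{and}\quad\Fl(z_y-\Phi(p))\le Cr.$$
\end{enumerate}
\end{prop}

The cycle $z_y$ will agree with $F(v)$ on a region $R_v\subset M$, as $v$ ranges over the vertices of a simplex. These pieces are joined along the walls between regions by slices of the chains $F(\sigma)$.

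\subsection{Choosing the walls}
Let $x_1,\dots,x_N$ be a maximal $r$-separated subset of $M$. The balls $B(x_i,r)$ cover $M$, and no point lies in more than $C$ of the balls $B(x_i,5r)$. Choose piecewise linear functions $h_i$ with $|h_i-d(x_i,-)|<r$. Then
$$B(x_i,r)\subset\{h_i\le a\}\subset B(x_i,4r)\qquad\text{for }a\in[2r,3r].$$

Let $\eta$ be much smaller than $r$, and choose $F$ as in \S\ref{sec:cycles}. We use an edgewise subdivision of a fixed triangulation of $P$, so that each simplex meets at most $C$ others however fine it is. Let $K_1$ be a subdivision of $M$ in which the $F(\sigma)$ are simplicial and the $h_i$ are linear.

For each vertex $v$ of $P$ and each $i$ we will choose $a_{v,i}\in[2r,3r]$, and set
$$A_{v,i}=\{h_i\le a_{v,i}\},\qquad W_{v,i}=\{h_i=a_{v,i}\}.$$
For a simplex $\sigma=(v_0<\dots<v_j)$ with $j\ge1$, define
$$e(\sigma)=\sum_{i_0,\dots,i_{j-1}}\sum_{\Delta}\big|F(\sigma)[\Delta]\big|\;\cH^k\Big(\Delta\cap\bigcap_{b<j}W_{v_b,i_b}\Big)\;+\sum_{u,v\in\sigma}\sum_i\|F(u)\|(W_{v,i}^\eta),$$
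where $\Delta$ runs over the $(k+j)$-simplices of $K_1$.

\begin{lem}\label{lem:walls}
If $\eta$ is small enough, the $a_{v,i}$ can be chosen so that $e(\sigma)\le\sqrt\eta$ for every $\sigma$.
\end{lem}
\begin{proof}
Choose them independently and uniformly at random. The $v_b$ are distinct, so the coarea inequality bounds the expectation of the first sum by $C_r\Ms(F(\sigma))\le C_r\eta$. A given point lies in $W_{v,i}^\eta$ with probability at most $C_r\eta$, so the second sum also has expectation at most $C_r\eta$. The event $e(\sigma)>\sqrt\eta$ therefore has probability at most $C_r\sqrt\eta$.

This event depends only on the choices made at the vertices of $\sigma$, so it shares variables with at most $C$ of the others. Recall the Lov\'asz local lemma \cite{EL}: finitely many events of probability at most $q$, each independent of all but $d$ of the others, can be avoided simultaneously if $4qd\le1$. It applies once $\eta$ is small.
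\end{proof}

Fix such a choice. Let $K$ be a subdivision of $K_1$, of mesh less than $r/10$, in which all the $A_{v,i}$ are subcomplexes.

\subsection{The discrete family}
Let $Q$ be the set of vectors $y=(y_v)$, indexed by the vertices of $P$, such that $0\le y_v\le N$, the support of $y$ spans a simplex, and $\max_v y_v=N$. This is a union of unit cubes of dimension at most $m$. In barycentric coordinates $p=\sum t_vv$, define
$$\pi(p)_v=N\min(1,(m+1)t_v).$$
The vertices of the smallest cube containing $\pi(p)$ are supported in the smallest simplex containing $p$.

For a vertex $y$ of $Q$, put $A_v=\bigcup_{i\le y_v}A_{v,i}$. One of these sets is all of $M$, so the sets $R_v=A_v\setminus\bigcup_{u<v}A_u$ partition $M$. Label a simplex $\tau$ of $K$ by the least vertex $\ell_y(\tau)=v$ for which $\tau\subset A_v$. The labelling is order-preserving, so defines a simplicial map $\ell_y:K'\to P$.

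The duality map
$$\mathsf D:C^{n-*}(K';G)\lra C_*(K;G),\qquad\mathsf D\beta=\sum_\tau\beta(\tau^*)\,\tau,$$
is a surjective quasi-isomorphism of bounded complexes of free $G$-modules, with the usual sign conventions. It therefore has a section $\alpha$ which is a chain map. Write $\sigma^\vee$ for the cochain on $P$ dual to $\sigma$. By (F1), the Alexander--Whitney cross product gives a cocycle
$$Z=\sum_\sigma\pm\,\sigma^\vee\times\alpha(F(\sigma))$$
on the simplicial set $P\times K'$, which represents $[\Phi]$. The signs depend only on $\dim\sigma$, and are positive for vertices. By the hypothesis of Theorem \ref{thm:B} and homotopy lifting, $Z$ lifts to a simplicial map $g:P\times K'\to Y$. Define
$$g_y=g\circ(\ell_y,\mathrm{Id}),\qquad z_y=\mathsf D\big((\ell_y,\mathrm{Id})^*Z\big).$$

\begin{lem}\label{lem:formula}
We have $z_y=\sum_v F(v)|_{R_v}+z'_y$, where $\Ms(z'_y)\le C\sqrt\eta$. If $y$ is supported on a single vertex $v$ then $z_y=F(v)$.
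\end{lem}
\begin{proof}
The cell $\tau^*$ is the signed sum of the complete flags of simplices starting at $\tau$. Evaluate a cup product on it, and first sum over the flags with a given initial segment. For a $k$-simplex $\tau$ this gives
$$z_y[\tau]=\sum_{j\ge0}\ \sum_{\tau=\tau_0<\dots<\tau_j}\pm F(\ell_y\tau_0,\dots,\ell_y\tau_j)[\tau_j],$$
where the sum is over flags with $\dim\tau_b=k+b$ and strictly increasing labels. The terms with $j=0$ give $\sum_vF(v)|_{R_v}$.

Now fix $\sigma=(v_0<\dots<v_j)$ in the support of $y$, with $j\ge1$, and consider a flag with these labels which makes a non-zero contribution. Then $\tau_j$ lies in a $(k+j)$-simplex $\Delta$ of $K_1$. For each $b<j$ choose $i_b\le y_{v_b}$ with $\tau_b\subset A_{v_b,i_b}$. The simplex $\tau_{b+1}$ has a larger label, so its interior is disjoint from this subcomplex. Hence $h_{i_b}-a_{v_b,i_b}$ is positive on the interior of $\tau_{b+1}$ and zero on $\tau_b$.

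It follows that $\tau_0\subset\Delta\cap\bigcap_{b<j}W_{v_b,i_b}$, and that $\Delta$ and the $i_b$ determine the affine spans of all the $\tau_b$. Moreover $\tau_{b+1}$ is the only simplex of $K$ in $\Delta$ which has its span, has $\tau_b$ as a face, and lies on the positive side of that face. So the flag is determined by $\tau_0$, $\Delta$ and the $i_b$. The total mass contributed by $\sigma$ is therefore at most $e(\sigma)\le\sqrt\eta$, and there are fewer than $2^{m+1}$ such simplices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cut}]
Part (i) holds by construction. Raising $y_v$ from $i-1$ to $i$ changes only the labels of simplices in $A_{v,i}\subset B(x_i,4r)$, which gives (ii). By Lemma \ref{lem:formula},
\begin{equation}\label{eq:local}
\|z_y\|(A)\le\sum_{y_v>0}\|F(v)\|(A)+C\sqrt\eta
\end{equation}
for every Borel set $A$. Together with (F2), this gives (iii) for small $\eta$.

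For (iv), choose $u$ with $y_u=N$. We may suppose that the support of $y$ is not just $u$. By (F2), $\|F(v)\|(R_v)\le\|F(u)\|(R_v^\eta)+\eta$. The set $R_v^\eta\setminus R_v$ lies in the union of the $W^\eta_{v',i}$ with $v'$ in the support of $y$, and this union has $\|F(u)\|$-measure at most $\sqrt\eta$ by Lemma \ref{lem:walls}. As the $R_v$ partition $M$,
$$\Ms(z_y)\le\Ms(F(u))+C\sqrt\eta\le\Ms(\Phi(p))+r.$$

Finally, join $y$ to the vertex supported on $u$ by lowering the other coordinates one step at a time. Each step changes the cycle by a cycle supported in some $B(x_i,5r)$, and each $i$ occurs at most $m$ times. Coning off shows that a cycle in such a ball has flat norm at most $Cr$ times its mass. By \eqref{eq:local} and the bounded overlap of these balls, $\Fl(z_y-F(u))\le Cr+C_r\sqrt\eta$. The result follows from (F2), for small $\eta$.
\end{proof}

\section{Smoothing by a local rule}\label{sec:smooth}

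We must now smooth all the $z_y$ in such a way that neighbours continue to agree outside a small ball. We will obtain the submanifolds as preimages, and bound their volume using the coarea formula and the $c$-energy of a map. Estimates of this type are familiar from the theory of maps with prescribed singularities \cite{ABO}. Write $K^{(s)}$ for the $s$-skeleton of $K$.

\begin{prop}\label{prop:smooth}
There are submanifolds $X_y\in\Psi(M\setminus K^{(s)})$ of finite volume, one for each vertex $y$ of $Q$, such that $\Fl([X_y]-z_y)\le r$ and $\|[X_y]\|$ is $r$-close to $\|z_y\|$. If $y,y'$ span an edge, then $X_y=X_{y'}$ outside a ball of radius $5r$.
\end{prop}
\begin{proof}
Let $T'\subset T$ be the Thom space over a finite Grassmannian, large enough to contain the $n$-skeleton. Embed it in $\bR^l$ as a semi-algebraic set, smoothly away from the basepoint, and let $U$ be an open neighbourhood which deformation retracts to it. We may take the retraction to be smooth over a neighbourhood of the zero section, and transverse to it. The preimage $B\subset U$ of the zero section is a submanifold of codimension $c$, closed as a subset, and co-oriented in the oriented case. The map $U\to Y$ is $(n-s-1)$-connected. A fibre $S^c\subset T'$ generates $\pi_c(U)=G$, and meets $B$ transversely in one point.

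\emph{Step 1: lifting over the dual skeleton.} Let $D\subset M$ be the union of the dual cells of dimension at most $n-s-1$. Working cell by cell, we construct Lipschitz maps $f_y:D\to U$, and homotopies from their images in $Y$ to $g_y|_D$. On cells of dimension less than $c$ both are constant.

If $\tau$ is a $k$-simplex, choose an $n$-simplex $\Delta\supset\tau$. In terms of barycentric coordinates $\lambda$, the set $\tau^*\cap\Delta$ is a $c$-cube with coordinates $\lambda_u/\lambda_v$, where $v$ is any vertex of $\tau$ and $u$ runs over the vertices of $\Delta$ not in $\tau$. Let $f_y|_{\tau^*}$ be smooth on this cube, equal to the basepoint outside a compact subset of its interior, and represent $z_y[\tau]$. We may take it to meet $B$ transversely in exactly $|z_y[\tau]|$ points. The required homotopy exists by Proposition \ref{prop:cut} (i). The map and the homotopy extend over the remaining cells of $D$, as $U\to Y$ is $(n-s-1)$-connected.

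On each closed cell, we make the same choice for $y$ and $y'$ whenever $g_y$ and $g_{y'}$ agree on that cell. This is possible because, by induction, the same choices have then been made on its boundary.

\emph{Step 2: spreading over $M\setminus K^{(s)}$.} Write $\lambda_{(j)}(x)$ for the $j$th largest barycentric coordinate of $x$, so that $K^{(s)}=\{\lambda_{(s+2)}=0\}$. For small $w>0$, put $\theta=\min(w,\lambda_{(s+2)})$ and define $\varrho:M\setminus K^{(s)}\to M$ by
$$\lambda_v(\varrho(x))=\frac{\min(\lambda_v(x),\theta(x))}{\sum_u\min(\lambda_u(x),\theta(x))}.$$
This map preserves each simplex. At least $s+2$ coordinates of $\varrho(x)$ are maximal, so it has image in $D$. It is locally Lipschitz, with $|d\varrho|=O(1/\theta)$. Here and below the implied constants may depend on everything except $w$.

For a $k$-simplex $\tau$, consider the open set where $\lambda_v>w$ for all vertices $v$ of $\tau$. The map $\varrho$ sends it into $\tau^*$, and is given in cube coordinates by $(\min(\lambda_u/w,1))_u$. Hence $f_y\circ\varrho$ is smooth on this set. For $a\in\bR^l$ in a small ball independent of $w$, the preimage of $B+a$ in this set consists of $|z_y[\tau]|$ sheets $\{\lambda_u=w\beta_u\}$, for constants $\beta_u\in(0,1)$. They are parallel to $\tau$ and oriented according to the sign of $z_y[\tau]$. These open sets cover $\{\lambda_{(k+1)}>w\}$.

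Let $\Omega=\{\lambda_{(k+1)}<2w\}\setminus K^{(s)}$. It has volume $O(w^{c+1})$, while $\{\lambda_{(s+2)}<t\}$ has volume $O(t^{n-s})$, and $n-s\ge c+2$. Therefore
\begin{equation}\label{eq:energy}
\int_\Omega|d(f_y\circ\varrho)|^c=O\Big(\int_\Omega\theta^{-c}\Big)=O(w).
\end{equation}
Using a locally finite partition of unity, mollify $f_y\circ\varrho$ to a smooth map $\tilde f_y:M\setminus K^{(s)}\to U$, leaving it unchanged outside $\Omega$. There are finitely many $y$, so we may use the same partition and the same radii for all of them. Take the radii less than $r/10$, and so small that \eqref{eq:energy} holds for $\tilde f_y$ and all images lie in a compact subset of $U$ independent of $w$.

\emph{Step 3: taking preimages.} Locally $B$ is a graph $\xi'=\psi(\xi'')$, for a splitting $\bR^l=\bR^c\times\bR^{l-c}$. The condition $\tilde f_y(x)\in B+a$ then reads
$$\tilde f_y'(x)-\psi(\tilde f_y''(x)-a'')=a'.$$
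Apply Sard's theorem and the coarea formula in the variable $a'$. They show that $\tilde f_y$ is transverse to $B+a$ for almost all small $a$, and that, integrating over a small fixed ball,
$$\int\cH^k\big(\Omega\cap\tilde f_y^{-1}(B+a)\big)\,da=O\Big(\int_\Omega|d\tilde f_y|^c\Big)=O(w).$$
Summing over $y$, we find a single $a$ such that every $X_y:=\tilde f_y^{-1}(B+a)$ is a submanifold and $\vol(X_y\cap\Omega)=O(w)$.

Outside $\Omega$ the manifold $X_y$ consists of the parallel sheets described in Step 2. Hence as $w\to0$ we have $[X_y]\to z_y$ in the flat norm and $\|[X_y]\|\to\|z_y\|$ weakly. We fix a sufficiently small $w$.

The germ of $X_y$ at a point $x$ depends only on the restriction of $g_y$ to dual cells contained in $B(x,r)$. The last assertion therefore follows from Proposition \ref{prop:cut} (ii).
\end{proof}

\section{Filling in the cubes}\label{sec:fill}

It remains to interpolate between the $X_y$. As we may introduce isolated singular points, this can be done by a form of the Alexander trick.

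\begin{prop}\label{prop:fill}
The assignment $y\mapsto(X_y,K^{(s)})$ extends to an embedded sweepout $Q\to\cS^s_k(M)$, whose singular sets have the form stated in Theorem \ref{thm:B}. For each point $p$ and vertex $y$ of a common cube,
$$\Ms\big([X_p]-[X_y]\big)\le C\big(\omega(Cr)+r\big).$$
\end{prop}
\begin{proof}
Write $\delta$ for any quantity of the form $C(\omega(Cr)+r)$. By Propositions \ref{prop:cut} (iii) and \ref{prop:smooth}, each $X_y$ has volume at most $\delta$ in any ball of radius $Cr$.

We extend over the cubes $I$ of $Q$ by induction on dimension. At the same time we construct sets $V_I\subset M$, each a union of at most $C$ balls of radius at most $Cr$, such that for each point $p$ and vertex $y$ of $I$,
\begin{equation}\label{eq:ind}
(X_p,\Sigma_p)=(X_y,K^{(s)})\text{ outside }V_I,\qquad\vol(X_p\cap V_I)\le\delta.
\end{equation}
This implies the estimate in the statement. The constants grow at each step, but there are at most $m$ steps. For a vertex take $V_I=\emptyset$.

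Suppose the family has been defined on $\partial I$. If $I$ is an edge, let $V$ be the ball of radius $5r$ given by Proposition \ref{prop:smooth}. Otherwise let $V$ be the union of the $V_{I'}$ over the proper faces $I'$ of $I$. In either case the family on $\partial I$ is constant outside $V$. Whenever two of the balls making up $V$ have doubles whose closures meet, replace them by a single ball containing both. After at most $C$ replacements we have covered $V$ by closed balls $\overline B(o_j,\rho_j)$, with $\rho_j\le Cr$, whose doubles are disjoint. Let $V_I$ be the union of the doubles. By induction, $\vol(X_p\cap V_I)\le\delta$ for $p\in\partial I$.

Fix a smooth non-decreasing function $\beta$ which is $0$ on $[0,1]$, positive on $(1,\infty)$, and $1$ on $[2,\infty)$. Define smooth maps $q_t:M\to M$ to be the identity outside $V_I$, and to be
$$q_t(x)=\big(1-t+t\beta(|x|/\rho_j)\big)\,x$$
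in normal coordinates at $o_j$. They preserve $V_I$ and are $C$-Lipschitz. For $t<1$ they are diffeomorphisms. The map $q_1$ collapses each $\overline B(o_j,\rho_j)$ to its centre, and is a diffeomorphism from the complement $M'$ of these balls to the complement of their centres.

Regard $I$ as the cone on $\partial I$. To the point $(p,t)$ with $t<1$ assign $(q_tX_p,q_t\Sigma_p)$, and to the cone point assign
$$\big(q_1(X_p\cap M'),\ q_1(\Sigma_p)\cup\{o_j\}_j\big),$$
which does not depend on $p\in\partial I$. This is continuous at the cone point, because $q_t^{-1}\to q_1^{-1}$ smoothly on compact sets which miss the centres.

The associated cycle and varifold are the pushforwards by $q_t$ of those of $X_p$, also when $t=1$. Both depend continuously on $(p,t)$, by induction, so we have an embedded sweepout. The Lipschitz bound gives \eqref{eq:ind}. Each singular set is the union of a smooth image of $K^{(s)}$ and a finite set.
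\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Compose the embedded sweepout of Proposition \ref{prop:fill} with $\pi:P\to Q$. By Propositions \ref{prop:cut} (iv), \ref{prop:smooth} and \ref{prop:fill}, both $\Fl([X_{\pi(p)}]-\Phi(p))$ and $\vol(X_{\pi(p)})-\Ms(\Phi(p))$ are at most $C(\omega(Cr)+r)$. By \eqref{eq:omega} this is less than $\epsilon$ when $r$ is small.
\end{proof}

\section{Spaces of cycles and widths}\label{sec:widths}

The Thom spaces $MO(1)$, $MSO(1)$ and $MSO(2)$ are Eilenberg--MacLane spaces. For all $c$ one has $\pi_{c+1}MO(c)=0$, and $\pi_{c+i}MSO(c)=0$ for $1\le i\le3$; see \cite[Chapter II]{Thom} and \cite{ABCD}.

\begin{proof}[Proof of Corollary \ref{cor:C}]
We have $n-s-2=c+(k-s-2)$, so in each case $P_{n-s-2}T=K(G,c)$. Part (i) follows from Theorem \ref{thm:A} and Almgren's equivalence $\cZ_k(M;G)\simeq\map(M,K(G,c))$ \cite{Almgren,GL}. The hypothesis of Theorem \ref{thm:B} holds for every sweepout, which gives (ii). For small $\epsilon$ the approximating sweepout has the same Almgren class, which gives (iii).
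\end{proof}

\begin{rem}
In the oriented case with $c\ge3$, part (i) fails for \emph{every} $M$ once $s\le k-6$. Indeed, the product of the Thom class and $p_1$ shows that $\pi_{c+4}(T)\otimes\mathbb Q\ne0$. By Theorem \ref{thm:A} this group is a summand of $\pi_{c+4}(\cS^s_k(M))\otimes\mathbb Q$, based in the component of the constant maps, whereas $\cZ_k(M;\bZ)$ has no homotopy above degree $c$.
\end{rem}

\section{Slices of cobordisms}\label{sec:slices}

Let $\mathcal C_d^+(M)^i$ be the category of oriented $d$-dimensional cobordisms in $[a,b]\times M$ whose height functions have isolated critical points, as in \cite[\S 9]{RW}. The question asked there is whether the set of oriented level sets of such cobordisms has a topology for which slicing, viewed as a functor to the category of paths, is an equivalence on classifying spaces.

\begin{prop}\label{prop:nogo}
Let $1\le d\le n$ with $d\not\equiv3\bmod4$, and let $S$ be any space. Suppose that a continuous functor $\mathcal C_d^+(M)^i\to\mathrm{Path}(S)$ sends each cobordism to a path whose value at any time depends only on the oriented level set at that time. Then the induced map of classifying spaces is not injective on $\pi_1$.
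\end{prop}
\begin{proof}
In a chart of $M$, take a round sphere $S^d\subset\bR\times\bR^d$ centred at height $0$. It is a cobordism from $\emptyset$ to $\emptyset$, so defines a loop in $B\mathcal C_d^+(M)^i$. Its oriented level sets at heights $t$ and $-t$ are equal. Its image in $S$ is therefore a path followed by its reverse, and is null-homotopic.

On the other hand, an embedding $M\subset\bR^\infty$ sends this loop to the class of $S^d$ in $\pi_1B\mathcal C_d^+(\bR^\infty)\cong\pi_0\mathbf{MTSO}(d)$ \cite{GMTW}. This class is non-zero: it is detected by the Euler characteristic if $d$ is even, and by the Kervaire semicharacteristic if $d\equiv1\bmod4$ (see \cite{Ebert}).
\end{proof}

\begin{rem}
For $d=1$ it follows that slicing does not induce an equivalence with McDuff's space $C^\pm(M)$ \cite{McDuff}, contrary to Theorem 9.5 of the first version of \cite{RW}. The slicing map is discontinuous at the curve $t=x^3$: as the curves $t=x^3-\varepsilon^2x$ converge to it, two points of the \emph{same} sign collide. The two spaces are nonetheless equivalent, by McDuff's theorem and the main theorem of \cite{RW}. Nothing we have used from \cite{RW} is affected.
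\end{rem}

\subsection{Concluding remarks}
Proposition \ref{prop:nogo} leaves open the case $d\equiv3\bmod4$. Theorem \ref{thm:B} concerns the families over which a min-max value is taken, and does not assert any regularity for the stationary varifolds which attain it. Nor does it prescribe a local model at the singular points. When $P$ is a manifold and $[\Phi]$ lifts all the way to $T$, one may ask whether the approximating family can be taken to consist of the slices of a single smooth submanifold of $P\times M$.

\end{document}
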